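# Simple wild parameters and simple supercuspidal representations in all residue characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gross and Reeder conjectured that the simple supercuspidal representations of a split simply connected group correspond to its simple wild parameters. We classify these parameters over every non-archimedean local field, with no restriction on the residue characteristic. We then construct the predicted bijection, with the predicted packet sizes and formal degrees. In positive characteristic it is the Fargues–Scholze correspondence. The main new cases are the exceptional groups at bad primes, where the parameters usually factor through no proper twisted Levi subgroup.

## 1. Introduction

Let $F$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$, and put $k=\overline{\mathbb F}_q$. Let $W_F\supset I\supset\mathcal P$ be the Weil, inertia and wild inertia groups. Let $G$ be split, almost simple and simply connected, with centre $Z_G$ and split maximal torus $T$. Its dual group $\widehat G$ is adjoint. Write $\mathfrak g$ for the Lie algebra of $\widehat G$, $r$ for its rank and $h$ for its Coxeter number, so that $\dim\mathfrak g=r(h+1)$.

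Dillery and Schwein [DS] study a discrete parameter through the Levi subgroups of $\widehat G$ that it normalizes. The general explicit constructions of packets, including the recent [Mi], use the same principle and need $p$ to be large. For small $p$, a discrete parameter may normalize no proper Levi subgroup. This paper treats the most basic class of wildly ramified parameters at every prime.

A *simple wild type* is a homomorphism $\varphi:I\to\widehat G$ with open kernel, taken up to conjugacy, such that
$$\mathfrak g^{I}=0,\qquad \operatorname{Sw}(\mathfrak g)=r .$$
An $L$-parameter is *simple wild* if its restriction to $I$ is. Such a parameter is discrete and trivial on $\mathrm{SL}_2$.

On the automorphic side, let $K^+$ be the pro-unipotent radical of an Iwahori subgroup. An affine generic character $\chi$ of $K^+$ has coordinates $(a_0,\dots,a_r)\in(\mathbb F_q^\times)^{r+1}$. For a character $\omega$ of $Z_G(\mathbb F_q)$, the representation
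$$\pi(\chi,\omega)=\operatorname{c-Ind}_{Z_G(\mathbb F_q)K^+}^{G(F)}(\omega\otimes\chi)$$
is irreducible and is called *simple supercuspidal*. Two such representations are isomorphic exactly when their data are $T(\mathbb F_q)$-conjugate [GR, §9].

Put $\lambda=\prod a_i^{n_i}$, where the $n_i$ are the labels of the affine Dynkin diagram. The *packet* $\Pi(\lambda,\omega)$ consists of the $\pi(\chi,\omega)$ with given $\lambda$ and $\omega$. It is a torsor under the cokernel of $T(\mathbb F_q)\to T_{\rm ad}(\mathbb F_q)$.

### Previous results

- Gross and Reeder conjectured that simple supercuspidals correspond to simple wild parameters. They described these parameters when $p$ does not divide the order of the Weyl group [GR, Prop. 5.6]. They also gave examples at some small primes, including examples built from Jordan subgroups [GR, §6].
- Kaletha [Kal] constructed the correspondence under restrictions on $p$.
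- Reeder [Re] and Bushnell–Henniart [BH3] proved that $\mathfrak g^I=0$ implies $\operatorname{Sw}(\mathfrak g)\ge r$.
- Over $\mathbb F_q((t))$, the local monodromy of a Kloosterman sheaf is simple wild. This is due to Heinloth–Ngô–Yun [HNY], and to Xu–Zhu [XZ, §4.5] for all $p$. It gives existence, but neither uniqueness nor the structure at bad primes.
- For classical groups, the parameters of simple supercuspidals have been studied at small primes using $\mathrm{GL}_n$; see [BH1], [HO], [AHKO]. Orthogonal simple wild parameters are also studied in [LM].

### New results

**Theorem A.** *Let $G$ and $F$ be arbitrary as above.*

1. *The depth $s$ of a simple wild type satisfies $\frac1{h+1}\le s\le\frac1h$. Hence Deligne's theory of close fields identifies the simple wild types, and parameters, of $F$ with those of $\mathbb F_q((t))$.*
2. *The group $k^\times$, acting by the rotations $t\mapsto\mu t$, acts simply transitively on the simple wild types. In particular, each is the local monodromy of a Kloosterman sheaf.*
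3. *The group $\varphi(\mathcal P)$ lies in a torus if and only if $p\nmid h$. For exceptional $\widehat G$ and $p\mid h$, it is given by the table.*

| $\widehat G$ | $p$ | $\varphi(\mathcal P)$ | slopes on $\mathfrak g$ (multiplicities) |
|---|---|---|---|
| $G_2$ | 2 | $2^3$ | $1/7$ (14) |
| $G_2$ | 3 | $3^{1+2}$ | $1/8$ (8), $1/6$ (6) |
| $F_4$ | 2 | $2^{2+3+6}$ | $1/14$ (28), $1/12$ (24) |
| $F_4$ | 3 | $3^3$ | $1/13$ (52) |
| $E_6$ | 2 | $2^{2+3+6}$ | $0$ (2), $1/14$ (28), $1/12$ (48) |
| $E_6$ | 3 | $3^3$ | $1/13$ (78) |
| $E_7$ | 2 | $2^{3+6}$ | $1/21$ (21), $3/56$ (112) |
| $E_7$ | 3 | $3^{1+3+3}$ | $0$ (1), $2/39$ (78), $1/18$ (54) |
| $E_8$ | 2 | $2^5$ | $1/31$ (248) |
| $E_8$ | 3 | $3^{2+8}$ | $1/32$ (32), $7/216$ (216) |
| $E_8$ | 5 | $5^3$ | $1/31$ (248) |

Here $p^{a+b+\cdots}$ denotes a group having a central series with elementary abelian factors of orders $p^a,p^b,\dots$.

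**Theorem B.** *There are exactly $(q-1)|Z_G(\mathbb F_q)|$ simple wild parameters. There is a canonical bijection $\phi\mapsto\Pi_\phi$ from them onto the packets of simple supercuspidals, with the following properties.*

1. *If $\operatorname{char}F=p$, then $\phi$ is the Fargues–Scholze parameter of every member of $\Pi_\phi$. If $\operatorname{char}F=0$, the bijection is transported from $\mathbb F_q((t))$ by Theorem A(1).*
2. *The centralizer $S_\phi$ is abelian, and its character group acts simply transitively on $\Pi_\phi$.*
3. *Every $\pi\in\Pi_\phi$ satisfies the formal degree conjecture of [HII].*

**Corollary C.** *Among the Levi subgroups normalized by a simple wild parameter there is a smallest one, and it contains the image of $\mathcal P$. It is a torus exactly when $p\nmid h$. It is $\widehat G$ in the nine rows of the table without slope $0$.*

We do not prove endoscopic character identities, or agreement with Fargues–Scholze in characteristic $0$. Nor do we exclude other representations having the same Fargues–Scholze parameter. The classical cases in §4 overlap with the works cited above.

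The key new step is the bound $s\le1/h$. It forces every $I$-stable semisimple subalgebra of $\mathfrak g$ to be very large relative to its fixed space under a tame generator. This leaves few possibilities, and an Artin–Schreier argument shows that each is rigid.

## 2. Ramification

All homomorphisms of $I$ are assumed to have open kernel. Write $I=\mathcal P\rtimes\overline{\langle\tau\rangle}$. For a homomorphism $\varphi$ of $I$, put
$$P=\varphi(\mathcal P),\qquad c=\varphi(\tau).$$
Then $P$ is a finite $p$-group and $c$ has order prime to $p$.

If $P=1$, the *depth* of $\varphi$ is $0$. Otherwise it is the largest $s$ with $\varphi(I^s)\neq1$ in the upper numbering, and we put $J=\varphi(I^s)$. The *slopes* of a representation $V$ are the depths of its irreducible constituents, counted with their dimensions. Their sum is the integer $\operatorname{Sw}(V)$.

We use the following standard facts; see [Se, Ch. IV and VI] and [De].

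**(R1)** Restriction to a totally tamely ramified extension of degree $m$ multiplies slopes by $m$. For induction from an open subgroup, $\operatorname{Sw}(\operatorname{Ind}U)=\operatorname{Sw}(U)+\dim U\cdot\operatorname{Sw}(\operatorname{Ind}1)$.

**(R2)** The group $J$ is elementary abelian and central in $P$. As an $\mathbb F_p[\tau]$-module it is a sum of copies of a simple module $L_s$ that depends only on $s$. We have $L_s=\mathbb F_p(\zeta)$, where $\tau$ acts by a root of unity $\zeta$ whose order is the prime-to-$p$ part of the denominator of $s$.

**(R3)** A uniformizer of $F$ identifies $W_F/I^1$, with its filtration, with the corresponding group for $\mathbb F_q((t))$, up to inner automorphism.

The next inequality is due to Bushnell and Henniart [BH3]. We include a short proof.

**Proposition 2.1.** *Every representation $V$ of $I$ satisfies $\operatorname{Sw}(V)\ge\dim V^c-\dim V^I$.*

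*Proof.* We may assume $V$ irreducible. If its slope is at least $1$, the claim is trivial. Otherwise, by (R3), we may work over $k((t))$.

The Katz–Gabber theorem [Ka1] extends the local extension cut out by $V$ to a Galois cover $Y\to\mathbb P^1$ with the same group. The cover has at most one other branch point, with inertia group conjugate to $\langle c\rangle$. By the Grothendieck–Ogg–Shafarevich formula, the multiplicity of $V$ in $H^1(Y)$ is $\operatorname{Sw}(V)-\dim V^c+\dim V^I$. ∎

**Lemma 2.2.** *Suppose $P\ne1$ and $c^m=1$, with $p\nmid m$. Then $s\ge1/m$. If $P$ is abelian, then $s\in\frac1m\mathbb Z$.*

*Proof.* The linear characters of $P$ extend to the inertia group of the tame extension of degree $m$. There their slopes are integers. ∎

The lemma also applies to a $\tau$-equivariant homomorphism from $\mathcal P$ to a group on which $\tau^m$ acts trivially, by passing to the semidirect product.

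**Lemma 2.3.** *Suppose all slopes of $\varphi:I\to\mathrm{GL}(V)$ equal $s>0$. Let $d$ be the order of $\tau$ on $L_s$. Then $\dim V^{c^d}=d\dim V^c$. If moreover $s=1/d$ and $\operatorname{Sw}(V)=\dim V^c$, then $c^d=1$ and $P=J$.*

*Proof.* We have $V^J=0$, and $c$ permutes the nontrivial characters of $J$ in orbits of length $d$. This gives the first claim. Under the further hypotheses $\dim V=d\dim V^c$, so $c^d=1$. The map $I\to\varphi(I)/J$ has depth less than $1/d$, so $P=J$ by Lemma 2.2. ∎

**Lemma 2.4.** *Work over $k((t))$. Let $Q\rtimes\langle c\rangle$ be a finite group, where $Q$ is a $p$-group, $c^m=1$ and $p\nmid m$. Suppose that $L_{1/m}$ occurs at most once in a $c$-stable central series of $Q$ with simple quotients. Then any two homomorphisms $I\to Q\rtimes\langle c\rangle$ with $\tau\mapsto c$ and depth in $(0,2/m)$ differ by a rotation. For each of them, $L_{1/m}$ is a quotient of $P$.*

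*Proof.* Consider the $\tau^m$-invariant characters $\mathcal P\to\mathbb F_p$ of depth less than $2/m$. They are those of the equations $y^p-y=at^{-1/m}$, with $a\in k$. So for a simple module $L$ on which $\tau^m=1$, the equivariant maps $\mathcal P\to L$ of depth less than $2/m$ form the space
$$\operatorname{Hom}_\tau(L^*,k\,t^{-1/m}).$$
This space is zero unless $L\cong L_{1/m}$, and then it is a line over $k$.

The substitutions $t^{1/m}\mapsto\mu t^{1/m}$ act transitively on the nonzero vectors of this line. Since complements to $\mathcal P$ are conjugate, they lift to automorphisms of $I$ that fix $\tau$.

Let $Q=Q_0\supset Q_1\supset\cdots$ be the series. Two equivariant homomorphisms $\mathcal P\to Q$ that agree modulo $Q_i$ differ modulo $Q_{i+1}$ by an equivariant map to $Q_i/Q_{i+1}$. Comparison with the trivial homomorphism shows that each of ours lands in $Q_j$, where $Q_j/Q_{j+1}\cong L_{1/m}$. By the same argument it is determined by the induced map to $Q_j/Q_{j+1}$, which is therefore nonzero. A rotation makes any two such maps equal. ∎

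## 3. The structure of simple wild types

Let $\sigma$ be an automorphism of finite order of a simple Lie algebra $\mathfrak s$, with $r'$ orbits on the Dynkin diagram. Then $\mathfrak s^\sigma$ is reductive of rank $r'$ [Kac, Ch. 8].

Put $h'=(\dim\mathfrak s-\operatorname{rk}\mathfrak s)/r'$. The outer class of $\sigma$ contains an automorphism having a nonzero semisimple eigenvector with eigenvalue $e^{2\pi i/h'}$. Any lift of a twisted Coxeter element has this property [Sp, §7].

A subalgebra is *toral* if it is abelian and consists of semisimple elements.

Since $\dim\mathfrak g^c\ge r$, Proposition 2.1 gives, for every $\varphi:I\to\widehat G$,
$$\mathfrak g^I=0\ \Longrightarrow\ \operatorname{Sw}(\mathfrak g)\ge r. \tag{3.1}$$
From now on $\varphi$ is simple wild. Then $\mathfrak g^c$ is a Cartan subalgebra, and Proposition 2.1 is an equality for $\mathfrak g$. By additivity,
$$\operatorname{Sw}(V)=\dim V^c\quad\text{for every $I$-stable subspace }V\subset\mathfrak g. \tag{3.2}$$

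**Proposition 3.1.** *We have $\frac1{h+1}\le s\le\frac1h$.*

*Proof.* The lower bound says that $s\dim\mathfrak g\ge r$, which is clear.

For the upper bound, consider the reductive algebra $\mathfrak h=\mathfrak g^J$. Take a $c$-orbit of its simple factors, consisting of $m$ copies of $\mathfrak s$. Let $r'$ and $h'$ be the numbers attached to $c^m|_{\mathfrak s}$, and put $\xi=e^{2\pi i/(mh')}$.

Choose $x$ in the connected subgroup with Lie algebra $\mathfrak s$ so that $c^mx$ has a nonzero semisimple eigenvector $X\in\mathfrak s$ with eigenvalue $\xi^m$. Put $g=cx$. Then $g^m$ acts on $\mathfrak s$ as $c^mx$. Hence
$$Y=\sum_{j=0}^{m-1}\xi^{-j}g^jX$$
is nonzero and semisimple, and $gY=\xi Y$.

Some homogeneous invariant polynomial on $\mathfrak g$ of positive degree at most $h$ does not vanish at $Y$. Its degree is a multiple of the order of $\xi$. Therefore $mh'\le h$.

The orbit thus contributes $mr'h'\le hr'$ roots to $\mathfrak h$, and it contributes at least $r'$ to $\dim\mathfrak h^c$. Summing over orbits gives
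$$\dim\mathfrak h\le r+h\dim\mathfrak h^c .$$
All slopes of $\mathfrak g/\mathfrak h$ equal $s$. By (3.2),
$$\dim(\mathfrak g/\mathfrak h)\ge h(r-\dim\mathfrak h^c)=h\operatorname{Sw}(\mathfrak g/\mathfrak h)=hs\dim(\mathfrak g/\mathfrak h).$$
So $s\le1/h$. ∎

With (R3), this proves Theorem A(1). Until §6, $I$ is the Galois group of $k((t))$.

For a $c$-orbit of simple factors as in the proof, put $\rho=\dim\mathfrak s/r'$. If $c^m$ acts on $\mathfrak s$ by an inner automorphism, then $\rho$ is the Coxeter number of $\mathfrak s$ plus one. The other values are
$$\rho({}^2A_n)=\frac{n(n+2)}{\lceil n/2\rceil},\quad \rho({}^2D_n)=\frac{n(2n-1)}{n-1},\quad \rho({}^3D_4)=14,\quad \rho({}^2E_6)=\frac{39}2 .$$

**Corollary 3.2 (ratio test).** *Every nonzero $I$-stable semisimple subalgebra $V\subset\mathfrak g$ has a $c$-orbit of simple factors with $m\rho\ge h$. If all slopes of $V$ are less than $1/h$, it has one with $m\rho>h$.*

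*Proof.* Summing over orbits, we have
$$\sum r'\le\dim V^c=\operatorname{Sw}(V)\le\frac{\dim V}h=\sum\frac{m\rho}{h}\,r'.$$
The second inequality is strict under the extra hypothesis. ∎

**Lemma 3.3.** *The algebra $\mathfrak g^P$ is toral and contains every $I$-stable toral subalgebra.*

*Proof.* The algebra $\mathfrak g^P$ is reductive and $c$ fixes no nonzero vector in it. So it has no simple factor.

Suppose the second claim fails. Then some $I$-stable toral subalgebra $\mathfrak z$ is irreducible of positive slope. By (3.2) there is a nonzero $X\in\mathfrak z^c$. Choose a weight $\alpha$ of $\mathfrak z$ on $\mathfrak g$ with $\alpha(X)\ne0$. Let $O$ be its $I$-orbit, and let $n$ be the number of $c$-orbits in $O$.

We have $\sum_{\beta\in O}\beta=0$, and $\beta(X)$ is constant on $c$-orbits. So $\beta(X)\ne0$ on at least two of them.

Put $V=\bigoplus_{\beta\in O}\mathfrak g_\beta$. Since $\mathfrak g^c$ is abelian, $V^c$ commutes with $X$. Hence $\dim V^c\le(n-2)\dim\mathfrak g_\alpha$. On the other hand, (R1) and Proposition 2.1 give
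$$\operatorname{Sw}(V)\ge\dim\mathfrak g_\alpha\cdot\operatorname{Sw}(\mathbb C[O])\ge(n-1)\dim\mathfrak g_\alpha .$$
This contradicts (3.2). ∎

Let $S$ be the torus $Z_{\widehat G}(P)^\circ$. The element $c$ has finitely many fixed points on $S$, so $x\mapsto x\,c(x)^{-1}$ is surjective on $S$.

Let $\widetilde G\to\widehat G$ be the simply connected cover, $\Lambda$ its kernel, and $\Lambda'$ the prime-to-$p$ part of $\Lambda$. Let $Z_\varphi$ be the centralizer of $\varphi(I)$ in $\widehat G$.

We use the following fact: in a connected reductive group, the component group of the centralizer of a finite $p$-subgroup is a $p$-group [JMO, Prop. A.4].

**Lemma 3.4.**

1. *We have $Z_\varphi\subset S$. The commutator of lifts, $\kappa(z)=[\tilde z,\tilde c]$, is an isomorphism $Z_\varphi\to\Lambda'$.*
2. *Any homomorphism $I\to\widehat G$ that agrees with $\varphi$ on $\mathcal P$ is conjugate to $\varphi$.*
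3. *No nontrivial rotation fixes the class of $\varphi$.*

*Proof.* (1) The image of $\kappa$ is killed by the order of $c$, so it lies in $\Lambda'$.

Suppose $\kappa(z)=1$. The centralizer of $\tilde c$ in $\widetilde G$ is connected, so $z$ lies in the maximal torus with Lie algebra $\mathfrak g^c$. Then $V=(z-1)\mathfrak g$ is an $I$-stable sum of root spaces with $V^c=0$. By (3.2), $V$ lies in the toral algebra $\mathfrak g^P$. Thus $V=0$ and $z=1$.

Let $\widetilde S$ be the identity component of the preimage of $S$. Apply the fact above to the Sylow $p$-subgroup of the preimage of $P$. It gives $\Lambda'\subset\widetilde S$. So every element of $\Lambda'$ equals $[x,\tilde c]$ for some $x\in\widetilde S$. The image of such an $x$ lies in $Z_\varphi\cap S$. This proves (1).

(2) The image $c'$ of $\tau$ lies in $Z_{\widehat G}(P)c$. Both $c$ and $c'$ have order prime to $p$. By the Schur–Zassenhaus theorem, applied modulo $S$, we may conjugate $c'$ into $Sc$ by $Z_{\widehat G}(P)$. All elements of $Sc$ are $S$-conjugate.

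(3) Suppose a rotation of prime order $\ell\ne p$ fixes the class. The Galois group of $k((t^\ell))$ is $\mathcal P\rtimes\overline{\langle\tau_0\rangle}$, with $\tau_0^\ell=\tau$. By assumption there is $g\in\widehat G$ with $\varphi(\tau_0x\tau_0^{-1})=g\varphi(x)g^{-1}$ for all $x\in I$.

Then $g^\ell=cz$ with $z\in Z_\varphi$. By (1), $g$ has finite order prime to $p$, and $z$ acts trivially on $\mathfrak g^P$. So $\tau_0\mapsto g$ extends $\varphi|_{\mathcal P}$ to a homomorphism with no invariants in $\mathfrak g$. Its Swan conductor is $r/\ell$, contradicting (3.1). ∎

Call $\varphi$ *toral* if $P$ lies in a torus. By Lemma 3.3, this holds whenever $\varphi(I)$ normalizes a maximal torus.

**Lemma 3.5** (compare [GR, Prop. 5.6])**.** *If $\varphi$ is toral, then $p\nmid h$. Any two toral types differ by a rotation.*

*Proof.* Here $S$ is a maximal torus. The representation $\mathfrak g/\operatorname{Lie}S$ is faithful for $\varphi(I)$, has dimension $rh$, and has conductor $r$. So all its slopes equal $1/h$. Lemma 2.2 gives $p\nmid h$. Lemma 2.3 gives $c^h=1$ and $P=J\subset S[p]$.

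The image $w$ of $c$ in the Weyl group has an eigenvalue of order $h$ on $S[p]$, hence on $\operatorname{Lie}S$. Therefore $w$ is a Coxeter element and this eigenvalue is simple [Sp, §4]. Coxeter elements are conjugate, and the lifts of $w$ are $S$-conjugate. Now apply Lemma 2.4 with $Q=S[p]$ and $m=h$. ∎

Simple wild types exist by [XZ, Cor. 4.5.7], and rotations act freely on them by Lemma 3.4(3). The next two sections prove transitivity and Theorem A(3).

## 4. Classical groups

We use two results on an irreducible representation $U$ of $I$ of dimension $d\ge2$.

**(K)** If $\operatorname{Sw}(U)=1$, then $\det U$ is tame, and $d$ and $\det U$ determine $U$ up to rotation [Ka2, 8.6.3].

**(BH)** Some twist $U'=U\otimes\chi$ satisfies $\frac d2\operatorname{Sw}(U')\le\operatorname{Sw}(\operatorname{End}U)$. This is [BH2, Thm. AS], applied to an extension of $U$ to the Weil group of a finite unramified extension.

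If $U$ is self-dual and $U'$ has slope less than $1$, we may take $\chi^2=1$. Indeed, $\chi^2$ occurs in $U'\otimes U'$ and so is tame. We can then replace $\chi$ by its $p$-part.

Since $I$ has cohomological dimension one, $\varphi$ lifts to $\mathrm{SL}(V)$, $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$. The slopes of $\operatorname{End}V$ are at most $1/h$. By (3.1) for $\mathrm{PGL}_d$, the representation $\operatorname{End}U$ has a slope at least $1/(d+1)$. Hence
$$\text{every irreducible constituent of $V$ has dimension $1$ or at least $h-1$.}\tag{4.1}$$
In the symplectic and orthogonal cases $V$ has no nonzero invariant isotropic subspace, because $\mathfrak g^I=0$.

**Type $A_{n-1}$.** Here $V$ is irreducible and $\operatorname{Sw}(\operatorname{End}V)=n-1$. By (BH), some twist of $V$ has conductor $1$. A further tame twist makes its determinant trivial. Apply (K).

**Type $C_n$, $h=2n$.** All constituents have even dimension, so $V$ is irreducible by (4.1). We have $\operatorname{Sw}(\operatorname{End}V)\le(4n^2-1)/2n<2n$. By (BH), some symplectic lift has conductor $1$. Apply (K).

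**Type $B_n$, $n\ge3$, $h=2n$.** Here $V$ is a faithful representation of $\widehat G$, so $1\le\operatorname{Sw}(V)\le(2n+1)/2n$. Thus $V$ has exactly one wild constituent $U$. It has conductor $1$ and dimension $2n$ or $2n+1$.

If $\dim U=2n+1$, then $p=2$, because a real representation of a group of odd order without fixed vectors has even dimension.

If $\dim U=2n$, then $V=U\oplus\det U$. Were $\det U$ trivial, $\mathfrak g=\mathfrak{so}(U)\oplus U$ would have conductor at least $n+1$, by (3.1). So $\det U$ is the tame character of order two, and $p$ is odd.

Thus $p$ determines the dimension and determinant of $U$. Apply (K).

**Type $D_n$, $n\ge4$, $h=2n-2$.** Suppose $V$ is reducible. By (4.1) it contains a character, which has order at most two. After twisting by it, $\varphi$ factors through $\mathrm{SO}_{2n-1}$. It is simple wild there by (3.2), so uniqueness follows from type $B_{n-1}$.

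It remains to exclude irreducible $V$. We have
$$\operatorname{Sw}(\operatorname{End}V)\le\frac{4n^2-1}{2n-2}<3n .$$
By (BH) we may assume $\operatorname{Sw}(V)\le2$. Since $s\ge1/(2n-1)$, we must have $\operatorname{Sw}(V)=2$.

The slope $1/n$ of $V$ exceeds $1/h$, so $I^{1/n}$ acts nontrivially through $\{\pm1\}$. By (R2), $p=2$ and $N=2n\ge8$ is a power of $2$. Clifford theory then shows that $V$ is irreducible under $\mathcal P$.

Commutators in $\mathrm{SO}(V)$ define a $c$-invariant pairing $J\times P\to\{\pm1\}$. Its left kernel is trivial, by Schur's lemma. Let $B\subset J$ be a simple submodule, with preimage $\widetilde B\subset\mathrm{SO}(V)$, and let $d$ be the order of $c$ on $B$. The group $P$ surjects onto $B^*$, so $d\ge h$ by Lemma 2.2. As $d$ is odd, $d\ge N-1$.

We claim that $\mathfrak g^B=0$. The pairing on $B$ is zero or nondegenerate.

- Suppose it is zero. Then $\widetilde B$ is abelian, and $P$ is transitive on its $|B|$ characters that are nontrivial on $-1$. Since $|B|\ge d+1\ge N$, each occurs exactly once in $V$. Squaring gives a $c$-invariant homomorphism $B\to\{\pm1\}$, which must be trivial. So these characters are real, and $(\wedge^2V)^B=0$.
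- Suppose it is nondegenerate. Then $|B|=4^i$ with $2^i\le N$, and self-duality of $B$ gives $d\mid2^i+1$. Hence $2^i=N$. So $V$ is irreducible under $\widetilde B$, and $\mathfrak g^B=0$.

All slopes of $\mathfrak g$ therefore equal $1/(N-1)$, and $P=J$ by Lemma 2.3. The pairing on $J$ is then nondegenerate, so $L_s$ is self-dual. This means that $-1$ is a power of $2$ modulo $N-1$, which is false for $N\ge8$.

Finally, suppose $p\nmid h$. In each type, the wild constituent found above has dimension $h$. Its restriction to $\mathcal P$ is therefore a sum of characters. Outside type $A$, the prime $p$ is odd. So $\varphi$ is toral. This proves Theorem A for classical groups.

## 5. Exceptional groups

### 5.1. Actions with a single slope

We use the following part of the classification of elementary abelian subgroups [Al], [Gr], [St].

**(J)** Let $H$ be an adjoint exceptional group. A non-toral elementary abelian $p$-subgroup has $p\in\{2,3,5\}$ dividing the Coxeter number. Its rank is at most $\operatorname{rk}H+1$, $5$ or $3$, respectively. In each of the cases
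$$(G_2,2^3),\quad(F_4,3^3),\quad(E_6,3^3),\quad(E_8,2^5),\quad(E_8,5^3),$$
there is exactly one conjugacy class of such subgroups $J$ that have finite centralizer and whose normalizer is transitive on their subgroups of order $p$. These are the *Jordan subgroups*. The centralizer $Z_H(J)$ is a $p$-group, of order $3^6$ for $E_6$. The normalizer induces $\mathrm{SL}(J)$.

For $n=2,3$, the group $\mathrm{PGL}_n$ has one class of non-toral elementary abelian subgroups, namely $J=(\mathbb Z/n)^2$. This subgroup is self-centralizing, and its normalizer induces $\mathrm{SL}(J)$. In $\mathrm{PSO}_8$, non-toral elementary abelian $p$-subgroups exist only for $p=2$.

**Proposition 5.1.** *Fix a simple Lie algebra $\mathfrak s$ with a tame outer action of $I$. Assume its type is untwisted exceptional, or one of $A_1,{}^2A_2,{}^3D_4,{}^2E_6$. Up to rotation and inner conjugation, there is at most one lift $I\to\operatorname{Aut}(\mathfrak s)$ that has a single slope and satisfies*
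$$\operatorname{Sw}(\mathfrak s)=\dim\mathfrak s^c=r'.$$
*In the untwisted exceptional cases, $P$ is a Jordan subgroup. In the other four cases, $P$ is $2^2$, $3^2$, $2^{3+6}$, $3^{3+3}$, respectively.*

*Proof.* Put $H=\operatorname{Inn}(\mathfrak s)$. The slope is $s=1/\rho$. The group $J\subset H$ has finite centralizer, so it is non-toral. The prime $p$ does not divide the order of the outer action. By (J), $p=2,3,2,3$ in the last four cases.

*Untwisted types and ${}^2A_2$.* Here $\rho$ is an integer prime to $p$. By Lemma 2.3, $c^\rho=1$ and $P=J$.

In the exceptional types $\rho\in\{7,13,19,31\}$, and the rank of $J$ is a multiple of the order of $p$ modulo $\rho$. The rank bounds in (J) leave only the five listed cases. In each of them $\rho=(|J|-1)/(p-1)$, and $c$ is transitive on the subgroups of order $p$. So $J$ is a Jordan subgroup.

In all these types, $J$ is thus unique up to conjugacy and $J\cong L_s$. Let $c,c'$ come from two lifts with the same $J$. They act irreducibly on $J$ with the same characteristic polynomial. So their actions are $\mathrm{SL}(J)$-conjugate, and we may assume $c'\in Z_H(J)c$. By Schur–Zassenhaus we may assume $c'=c$. Apply Lemma 2.4 with $Q=J$.

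*Types ${}^3D_4$ and ${}^2E_6$.* Here $s=1/14$ and $2/39$, so $\tau$ has order $d=7$ and $13$ on $L_s$, respectively. The automorphism $\sigma=c^d$ has the same outer class as $c$. By Lemma 2.3, $\dim\mathfrak s^\sigma=14$ and $52$.

Kac's classification shows that $\sigma$ is $H$-conjugate to the pinned automorphism. So $H^\sigma$ is $G_2$ or $F_4$, and $c$ has order $m=21$ or $26$.

Write $c=\sigma c_1$. Then $J$ and $c_1$ lie in $H^\sigma$, and $c_1$ has order $d$ and acts on $J$ as $c$ does. The preceding argument, applied in $H^\sigma$, shows that $J$ is a Jordan subgroup of $H^\sigma$ and that $(J,c_1)$ is unique up to conjugacy.

We have $P\subset Q:=Z_H(J)$. For $E_6$, (J) gives $|Q/J|=3^3$. For $D_4$, the group $J\subset G_2\subset\mathrm{SO}_8$ acts on $\mathbb C^8$ by its regular representation. Its centralizer in $\mathrm{PSO}_8$ is an extension of the $8$ translations of the eigenlines by $2^6$ sign changes. So $|Q/J|=2^6$.

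In both cases $|Q/J|=|L_{1/m}|$ and $J\not\cong L_{1/m}$. Also $s<2/m$. Lemma 2.4 gives uniqueness and $P=Q$. ∎

### 5.2. The remaining types

Let $\widehat G$ be exceptional. Lemma 3.5 treats toral $\varphi$. Proposition 5.1 treats the case $\mathfrak g^J=0$, which occurs only for the five pairs $(\widehat G,p)$ in (J). Assume now that **$\varphi$ is not toral and $\mathfrak g^J\ne0$**.

**Step 1: the ambient subgroup.** The group $\varphi(I)$ normalizes the proper positive-dimensional subgroup $Z_{\widehat G}(J)$. So it lies in a maximal closed subgroup $M$ of positive dimension. This $M$ is not parabolic, because $\mathfrak g^I=0$. Also $M^\circ$ is not a maximal torus, because $\varphi$ is not toral.

By the classification of Dynkin and Liebeck–Seitz [LS, Cor. 2], $M^\circ$ is in the following list. Here $T_i$ is a torus of dimension $i$, and a tilde marks a factor that is not conjugate to its partner.

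| $\widehat G$ | $h$ | excluded by the ratio test | remaining |
|---|---|---|---|
| $G_2$ | 6 | $A_1,\ A_1\tilde A_1$ | $A_2$ |
| $F_4$ | 12 | $A_1,\ A_1G_2,\ A_1C_3,\ A_2\tilde A_2,\ B_4$ | $D_4$ |
| $E_6$ | 12 | $A_2,\ G_2,\ C_4,\ A_2G_2,\ A_1A_5$ | $A_2^3,\ F_4,\ D_4T_2$ |
| $E_7$ | 18 | $A_1,\ A_2,\ A_1A_1,\ A_1G_2,\ A_1F_4,\ G_2C_3,\ D_4,\ A_1D_6,\ A_7,\ A_2A_5,\ A_1^3D_4$ | $A_1^7,\ E_6T_1$ |
| $E_8$ | 30 | $A_1,\ B_2,\ A_1A_2,\ A_1G_2^2,\ G_2F_4,\ A_1E_7,\ A_2E_6,\ D_8,\ A_8,\ D_4^2,\ A_4^2,\ A_1^8$ | $A_2^4$ |

In each excluded case, every possible orbit has $m\rho<h$. For example, $m\rho\le63/4$ for $A_7$, and $m\rho\le28,24,24$ for $D_4^2,A_4^2,A_1^8$. Each remaining case is a single conjugacy class.

Suppose $M=F_4\subset E_6$. Then $\varphi$ is simple wild for $F_4$, by (3.2), and is not toral. Its depth is not $1/13$, since that would force $\mathfrak g^J=0$. By the row for $F_4$, it normalizes $D_4$, hence also $D_4T_2$. So we may discard $M=F_4$.

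In the other cases $M/M^\circ$ is $\mathbb Z/2$, $S_3$, $\mathrm{GL}_3(2)$ or $\mathrm{GL}_2(3)$, and its elements have order less than $h$. By Lemma 2.2, $P\subset M^\circ$. So every $c$-orbit of simple factors of $V=[\mathfrak m,\mathfrak m]$ is $I$-stable, where $\mathfrak m=\operatorname{Lie}M$. The ratio test, applied to each orbit, shows that there is only one orbit.

For $A_2^3\subset E_6$, the image of $c$ in $M/M^\circ=S_3$ then has order $3$, so $p\ne3$. We have $\operatorname{Sw}(V)=2$ and $\dim V=24$. So all slopes of $V$ equal $1/12$, and $V^J=0$. By (J) for $\mathrm{PGL}_3$, this requires $p=3$, a contradiction.

Six cases remain. In the table, the twist of the simple factor $\mathfrak s$ is forced by the ratio test. We write $\bar c$ for the image of $c$ in $M/M^\circ$, and $Z_M$ for the centre of $M^\circ$. The last column is established in Step 3.

| $\widehat G$ | $M^\circ$ | $M/M^\circ$ | $\mathfrak s$ | $m$ | order of $\bar c$ | $Z_M$ | $p$ |
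|---|---|---|---|---|---|---|---|
| $G_2$ | $A_2$ | $\mathbb Z/2$ | ${}^2A_2$ | 1 | 2 | $\mathbb Z/3$ | 3 |
| $F_4$ | $D_4$ | $S_3$ | ${}^3D_4$ | 1 | 3 | $2^2$ | 2 |
| $E_6$ | $D_4T_2$ | $S_3$ | ${}^3D_4$ | 1 | 3 | $T_2$ | 2 |
| $E_7$ | $A_1^7$ | $\mathrm{GL}(Z_M)$ | $A_1$ | 7 | 7 | $2^3$ | 2 |
| $E_7$ | $E_6T_1$ | $\mathbb Z/2$ | ${}^2E_6$ | 1 | 2 | $T_1$ | 3 |
| $E_8$ | $A_2^4$ | $\mathrm{GL}(Z_M)$ | ${}^2A_2$ | 4 | 8 | $3^2$ | 3 |

**Step 2: $V$ has a single slope.** By (3.2), $\operatorname{Sw}(V)>0$. Let $J'\subset\operatorname{Inn}(V)$ be the last nontrivial ramification group of the action on $V$. Put $V_0=V^{J'}$. This is a proper reductive subalgebra of $V$, and all its slopes are less than $1/h$.

Suppose $[V_0,V_0]\neq0$. Then it has an orbit with $m\rho>h$. This is impossible in each case.

- Proper semisimple subalgebras of $A_2$, $A_1^7$, $A_2^4$ have dimension at most $3,18,27$. These numbers are at most $h$.
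- If $V=D_4$, then $V_0$ lies in a proper reductive subalgebra of maximal rank, hence in $A_1^4$ or $A_3T_1$. So $m\rho\le12$.
- If $V=E_6$, the only proper orbits of rank at most $6$ with $m\rho>18$ consist of three copies of ${}^2A_2$ or of $G_2$. The algebra $G_2^3$ is not a root subalgebra of $E_6$. The centralizer of $A_2^3$ in $\operatorname{Inn}(V)$ has order $3$ and contains $J'$, so $p=3$. But $m=3$ divides the order of $c$, a contradiction.

So $V_0$ is toral. Suppose $V_0\ne0$. Its centralizer in $V$ is then a proper $I$-stable Levi subalgebra. We claim that it is a Cartan subalgebra.

For $A_1^7$ this holds because $c$ is transitive on the factors. In proper Levi subalgebras of $A_2$, $A_2^4$, $D_4$, $E_6$, all orbits have $m\rho\le3,27,9,16$, respectively. These numbers are less than $h$, so the ratio test proves the claim.

Thus $\varphi(I)$ normalizes a maximal torus of $\widehat G$, contrary to assumption. Hence $V_0=0$.

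**Step 3: the invariants.** The stabilizer of $\mathfrak s$ in $I$ is the Galois group of $k((t^{1/m}))$. By Step 2 and (3.2), its action on $\mathfrak s$ satisfies the hypotheses of Proposition 5.1. This gives the last column of the table.

The six pairs $(\widehat G,p)$ are distinct. They all have $p\mid h$, and they differ from the five pairs in (J). So $(\widehat G,p)$ determines which case occurs.

The slope of $V$ is $1/(m\rho)$, which is less than $1/(h+1)$ in each row. Therefore $J$ acts trivially on $V$, and $J\subset Z_M$. In each row $c$ acts irreducibly and nontrivially on $Z_M[p]$, so $J=Z_M[p]$. By maximality of $M$, we have $\mathfrak g^J=\mathfrak m$. Now (3.2) gives
$$s=\frac{r-r'}{\dim\mathfrak g-\dim\mathfrak m}.$$

The conjugacy class of $\bar c$ is also determined. When $M/M^\circ=\mathrm{GL}(Z_M)$, it is determined by $Z_M\cong L_s$. In the other rows it is determined by its order.

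By Lemma 2.2, $P$ maps trivially to the abelianization of $M^\circ$. Hence $P\cap Z_M=J$.

For $m=1$, Proposition 5.1 gives $P/J$. For $m=7$ and $m=4$, Lemma 2.3 shows that $P/J$ is a sum of copies of $L_{1/21}$ and $L_{1/32}$, respectively. There is only one copy, because its characters on $V$ form a single $c$-orbit. These modules have orders $2^6$ and $3^8$. This completes the table in Theorem A.

**Step 4: uniqueness.** Let $\varphi,\varphi'$ be two types in the same row. By Step 3 we may assume that they have the same $M$ and the same $\bar c$.

By Proposition 5.1, after a rotation some $g\in\operatorname{Inn}(\mathfrak s)$ intertwines their actions on $\mathfrak s$. The inner automorphisms $c'^{\,j}gc^{-j}$ of the successive factors then intertwine their actions on $V$. So, after conjugation by $M^\circ$, the two types agree modulo $Z_M$.

On $\mathcal P$ their ratio is an equivariant homomorphism to $Z_M$ of depth at most $1/h$. It is trivial by Lemma 2.2, because $\bar c$ has order less than $h$. By Lemma 3.4(2), the two types are conjugate. This proves Theorem A. ∎

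*Proof of Corollary C.* A simple wild parameter normalizes the Levi subgroup $Z_{\widehat G}(S)$, which contains $P$. By Lemma 3.3, the connected centre of any other Levi subgroup that it normalizes lies in $S$. So $Z_{\widehat G}(S)$ is the smallest. The rest follows from Theorem A(3). ∎

## 6. Proof of Theorem B

**Counting parameters.** By Theorem A(1), we may count over $\mathbb F_q((t))$. Choose a Frobenius element $\Phi\in W_F$ with $\Phi\tau\Phi^{-1}=\tau^q$.

Frobenius acts on the $k^\times$-torsor of types compatibly with $\mu\mapsto\mu^q$. Since $\mu\mapsto\mu^{q-1}$ is surjective on $k^\times$, exactly $q-1$ types are fixed. These are the types that extend to $W_F$.

For a fixed type $\varphi$, the possible values $f=\phi(\Phi)$ form a torsor under $Z_\varphi$. Conjugating the commutator that defines $\kappa$ gives $\kappa(z)=\kappa(fzf^{-1})^q$. So $f$ acts on $Z_\varphi\cong\Lambda'$ by $q^{-1}$.

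The conjugacy classes of extensions form a torsor under the coinvariants of this action, and $S_\phi$ is the group of invariants. Both groups have order $|\Lambda[q-1]|=|Z_G(\mathbb F_q)|$. Hence there are $(q-1)|Z_G(\mathbb F_q)|$ parameters. This is also the number of packets $\Pi(\lambda,\omega)$.

**The bijection in characteristic $p$.** We use the following known properties of the Fargues–Scholze parametrization.

- It is defined by excursion operators that act integrally for every $\ell\ne p$. It is invariant under $G_{\rm ad}(F)$ and compatible with central characters [FS, Ch. IX].
- It is independent of $\ell$ [Sch].
- It agrees with the Genestier–Lafforgue parametrization, and so is compatible with V. Lafforgue's global parameters up to semisimplification [GL], [LH].

Write $\phi_{\lambda,\omega}$ for the parameter of the members of $\Pi(\lambda,\omega)$.

Heinloth, Ngô and Yun construct a cusp form on $\mathbb P^1$ whose component at infinity lies in some $\Pi(\lambda_0,1)$, and whose Hecke eigenvalues are given by the Kloosterman sheaf. By Chebotarev's theorem, the adjoint representation of its global parameter agrees with the adjoint Kloosterman sheaf up to semisimplification. At infinity that sheaf has conductor $r$ and no inertia invariants [HNY], [XZ, §4.5]. Hence $\phi_{\lambda_0,1}$ is simple wild.

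Rotations by $\mathbb F_q^\times$ act simply transitively on the values of $\lambda$. By transport of structure, all the $\phi_{\lambda,1}$ are simple wild. Their restrictions to $I$ are distinct, by Lemma 3.4(3).

Suppose that $\omega/\omega'$ has $\ell$-power order, with $\ell\ne p$. The natural $\overline{\mathbb Z}_\ell$-lattices in $\pi(\chi,\omega)$ and $\pi(\chi,\omega')$ have the same reduction. So the excursion operators act on them by congruent scalars. Reduction modulo $\ell$ is injective on conjugacy classes of homomorphisms from a finite $p$-group to $\widehat G$. The two parameters therefore have conjugate restrictions to $\mathcal P$.

The order of $Z_G(\mathbb F_q)$ is prime to $p$. Changing $\omega$ one prime at a time shows that $\phi_{\lambda,\omega}$ and $\phi_{\lambda,1}$ are conjugate on $\mathcal P$. By Lemma 3.4(2), they are conjugate on $I$.

So every $\phi_{\lambda,\omega}$ is simple wild. Its restriction to $I$ determines $\lambda$, and its central character determines $\omega$. The map $(\lambda,\omega)\mapsto\phi_{\lambda,\omega}$ is thus injective, and it is bijective by the count.

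**Characteristic $0$.** A uniformizer identifies the data $(\chi,\omega)$ for $F$ with those for $\mathbb F_q((t))$. By Theorem A(1), it also identifies the simple wild parameters. Changing the uniformizer changes both identifications by the same rotation. So the transported bijection does not depend on this choice. This proves (1).

**Packets.** Regard $\mathbb F_q^\times$ as a quotient of tame inertia. The commutator pairing identifies $S_\phi$ with $\operatorname{Hom}(\mathbb F_q^\times,\Lambda)$. The group $\Lambda$ is dual to $\pi_1(G_{\rm ad})$. Hence the character group of $S_\phi$ is
$$\pi_1(G_{\rm ad})\otimes\mathbb F_q^\times=\operatorname{coker}\bigl(T(\mathbb F_q)\to T_{\rm ad}(\mathbb F_q)\bigr).$$
This group acts simply transitively on $\Pi_\phi$, which proves (2).

**Formal degrees.** Take an additive character of level zero. The measure of [HII] gives $G(\mathcal O_F)$ volume $q^{-\dim G}|G(\mathbb F_q)|$, so $K^+$ has volume $q^{-(\dim\mathfrak g+r)/2}$.

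The adjoint representation of $\phi$ has trivial $L$-factor and Artin conductor $\dim\mathfrak g+r$. Therefore
$$\deg\pi=\frac{q^{(\dim\mathfrak g+r)/2}}{|Z_G(\mathbb F_q)|}=\frac{|\gamma(0,\operatorname{Ad}\phi)|}{|S_\phi|}.$$
Since $S_\phi$ is abelian, this is the conjectured formula. ∎
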